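# A multiphase monotonicity formula for asymptotic functions: sharp defect relation and inverse problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the asymptotic functions of an entire function $f$ of order $\mu\in[1/2,\infty)$, that is, the entire functions $a$ such that $f-a\to0$ along some path to infinity. We prove that numbers $\rho_1\le\rho_2\le\dots$ in $[0,1/2)$ occur as the orders of distinct asymptotic functions of some such $f$ if and only if
$$\frac1\mu+\sum_{j\ge2}\min\Big\{\frac1{\rho_j}-2,\ \frac1\mu\Big\}\le2 .$$
The paths are arbitrary and may cross each other infinitely often. The main tool is a monotonicity formula of Alt–Caffarelli–Friedman type in which the phases may overlap and are indexed by a vector space.

## 1. Introduction

Many growth estimates in analysis come from a competition for space. Several non-negative subharmonic functions, the *phases*, have disjoint supports, and each must grow at a rate inversely proportional to the angle it occupies. This is the mechanism of Carleman's inequality [C] and of the Alt–Caffarelli–Friedman formula [ACF], [CTV].

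Bogosel and Velichkov [BV, §3.3] included in this count the *void*, the region that no phase enters. If the void takes a fraction $\vartheta(r)$ of the circle of radius $r$, their two-phase functional satisfies $\Phi'/\Phi\ge4\vartheta(r)/r$, so a void of positive density changes the exponent of growth. They used this to exclude certain junctions in a shape optimization problem. Here we apply the same count at infinity, to a problem in which the size of the void is the unknown.

An entire function $a$ is an *asymptotic function* of an entire function $f$ if $f-a\to0$ along a curve tending to infinity. We consider the following problem, which goes back to Denjoy [D].

*How many distinct asymptotic functions of order less than $1/2$ can an entire function of order $\mu$ have, and what can their orders be?*

**Remark 1.1 (Two limit cases).** If the asymptotic functions are constants or polynomials, there are at most $2\mu$ of them, by the Denjoy–Carleman–Ahlfors theorem. If order $1/2$ is allowed, there may be uncountably many: every multiple of $\sin\sqrt z/\sqrt z$ is an asymptotic function of $e^{-z}$.

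Earlier work gives conditions under which the bound $2\mu$ persists. Denjoy proved it when the paths are rays and the orders are less than $1/(2+\mu^{-1})$. For arbitrary paths it was proved by Somorjai [S] for orders less than $1/30$, by Fenton [F] for orders less than $1/4$, and by Hayman [H, Theorem 8.13] for order $1/4$, minimal type. Hinkkanen, Miles and Rossi [HMR] obtained it under additional hypotheses on $f$ and the paths. Whether it holds for all orders less than $1/2$ is Problem 2.3 in [HL]. For arbitrary paths and orders above $1/4$ we know of no published bound at all.

Our main result is a necessary and sufficient condition. We use the convention $1/0=\infty$.

**Theorem 1.2.** *Let $1/2\le\mu<\infty$, and let $\rho_1\le\rho_2\le\dots$ be a finite or infinite sequence in $[0,1/2)$.*

*(i) If an entire function of order $\mu$ has distinct asymptotic functions $a_j$ of orders $\rho_j$, then*
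$$\frac1\mu+\sum_{j\ge2}\min\Big\{\frac1{\rho_j}-2,\ \frac1\mu\Big\}\le2 .\tag{1.1}$$

*(ii) If (1.1) holds, there is an entire function of order $\mu$ with distinct asymptotic functions $a_j$ of orders $\rho_j$.*

The following is an immediate consequence.

**Corollary 1.3.** *An entire function of order $\mu\in[1/2,\infty)$ has at most countably many asymptotic functions of order less than $1/2$, and their orders satisfy $\sum_j(1/2-\rho_j)<\infty$. For $0<\rho<1/2$, the largest possible number of asymptotic functions of order at most $\rho$ is*
$$\max\Big\{\lfloor2\mu\rfloor,\ 1+\Big\lfloor\frac{2-1/\mu}{1/\rho-2}\Big\rfloor\Big\}.$$

**Remark 1.4.** Denjoy's condition for rays is therefore sufficient for arbitrary paths. If $\mu>1/2$ and $\rho$ is close to $1/2$, the number above is finite but exceeds the bound proposed in [HL].

The terms in (1.1) are angles divided by $\pi$. Two asymptotic functions may be separated by a tract in which $f$ grows fast, which costs an angle $\pi/\mu$. They may also be separated by a void zone in which $f$ is no larger than they are, which costs $\pi/\rho_j-2\pi$.

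The difficulty is that two paths may meet wherever $a_j-a_l$ is small. The paths then have no cyclic order, and estimates for pairs cannot be added. We therefore treat all rational linear combinations at once, using the next theorem. Throughout the paper $\zeta=t+i\theta$.

**Theorem 1.5.** *Let $V$ be a vector space of dimension $N\ge1$ over $\mathbb Q$, and let $g\mapsto H_g$ be a linear map into the functions holomorphic on $\{t\ge0\}$. Suppose that:*

*(a) $H_g$ is unbounded for every $g\ne0$;*

*(b) there are a basis $g_1,\dots,g_N$ and numbers $0<\sigma_1\le\dots\le\sigma_N$ with $\log|H_{g_m}|\le Ce^{\sigma_mt}$;*

*(c) $K(\zeta)\subset V$ is a measurable family of subspaces, taking finitely many values, such that each $H_g$ is bounded on $\{\zeta: g\in K(\zeta)\}$, and $w(t):=\int_{\mathbb R}\operatorname{codim}K(t+i\theta)\,d\theta$ is bounded.*

*Then*
$$\liminf_{T\to\infty}\frac1T\int_0^Tw(t)\,dt\ \ge\ \sum_{m=1}^N\frac\pi{\sigma_m}.$$

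For $N=1$ this is the classical estimate of Ahlfors and Carleman. The general case borrows several ideas besides the count of [BV].

- The passage to limits of subharmonic functions follows Eremenko and Sodin [ES].
- Lemma 4.1 is related to the lower envelope theorem of [EFS], and to Tsirelson's theorem [T] in higher dimension. We prove it by semiconvexity, as in the theory of viscosity solutions.
- The minimization over flags imitates the Harder–Narasimhan filtration, as used in [FW].
- The bases in Lemma 4.2 are the minimal-span bases of coding theory [KS].
- The final averaging is a form of Furstenberg's correspondence principle.
- The proof of (ii) uses Keldysh's method of correcting jumps by weighted Cauchy integrals.

Section 2 collects the tools. In Section 3 we deduce Theorem 1.2 from Theorem 1.5. Section 4 contains the monotonicity formula and Section 5 the proof of Theorem 1.5; neither depends on Section 3. Section 6 gives some remarks and open questions.

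## 2. Preliminaries and main tools

### 2.1. Paths and growth estimates

A *path* is a simple, locally finite polygonal line from $0$ to $\infty$. Every asymptotic curve can be replaced by a path. For a set $Z$ in the $z$-plane, $|Z|_t$ denotes its angular measure on the circle $|z|=e^t$. For a set in the $\zeta$-plane, it denotes the length of its section at abscissa $t$. We use four classical results (see [GM] and [H]).

**Beurling's estimate.** Suppose that a continuum joins the centre of a disc of radius $R$ to its boundary. In the disc slit along this continuum, the harmonic measure of the circle at distance $d$ from the centre is at most $C(d/R)^{1/2}$. For $0<\sigma<1/2$ this has two standard consequences.

- (B1) If $X$ is a finite union of paths, there is a continuous $h\ge0$, harmonic off $X$, with $h=1+|z|^\sigma$ on $X$ and $h\le C(1+|z|^\sigma)$ everywhere.
- (B2) Let $u$ be subharmonic in a domain disjoint from some path. If $u\le C(1+|z|^\sigma)$ and $u\le0$ at the finite boundary points, then $u\le0$.

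**Carleman's inequality.** Let $u\ge0$ be continuous, subharmonic in $\mathbb C$ and not identically zero. Suppose that $u$ vanishes outside a domain $D$ disjoint from some path. Then
$$\log\max_{|z|=e^{T+1}}u\ \ge\ \pi\int_{t_0}^T\frac{dt}{|D|_t}-C.$$
If $u=O(|z|^{\mu'})$ for all $\mu'>\mu$, the Cauchy–Schwarz inequality gives
$$\liminf_{T\to\infty}\frac1T\int_0^T|D|_t\,dt\ge\frac\pi\mu.\tag{2.1}$$

**Wiman's theorem.** A transcendental entire function of order less than $1/2$ is not polynomially bounded on any unbounded connected set.

**Lindelöf's theorem.** If a function is bounded and holomorphic in the region between two disjoint curves tending to infinity, and has a limit along each, then the two limits are equal.

### 2.2. Compactness, semiconvexity and the $\bar\partial$-equation

A bounded sequence of subharmonic functions $u_k$ has a subsequence converging in $L^1_{loc}$ and almost everywhere to a subharmonic function $u$. Along it, $\limsup_k\sup_Eu_k\le\sup_Eu$ for every compact set $E$ (Hartogs' lemma, [Hö1, Theorem 4.1.9]).

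A semiconvex function is twice differentiable almost everywhere. Its distributional Laplacian is the pointwise one plus a non-negative singular measure.

If $\varphi$ is smooth and $\Delta\varphi>0$ in a plane domain, the equation $\bar\partial u=\psi$ has a solution with $\int|u|^2e^{-\varphi}\le C\int|\psi|^2e^{-\varphi}/\Delta\varphi$, provided the right side is finite [Hö2, Lemma 4.4.1].

### 2.3. Mittag-Leffler functions

The function $E_{\alpha,\beta}(z)=\sum_kz^k/\Gamma(\alpha k+\beta)$ has order $1/\alpha$. We need two consequences of its asymptotic expansion [GKMR, Chapters 3 and 4].

For $\mu\ge1/2$, the function $P=E_{1/\mu,1}$ satisfies $|P(z)|\le Ce^{|z|^\mu}$, and $P(x)\ge ce^{x^\mu}$ for $x\ge0$. It is bounded for $\pi/(2\mu)\le|\arg z|\le\pi$.

For $0<\rho<1/2$ put $e_\rho=E_{1/\rho,2}$ and $\phi_\rho(\zeta)=\rho\, e^{-\rho\zeta}\exp(e^{\rho\zeta})$. Put also $e_0=1$. For fixed $\theta$, as $t\to\infty$,
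$$e_\rho(e^\zeta)=\sum_{k:\ |\theta+2\pi k|<\pi/(2\rho)}\phi_\rho(\zeta+2\pi ik)+o(1).$$
Thus, if $\rho>1/4$ and $\delta=\pi/\rho-2\pi$,
$$\phi_\rho(\zeta)-e_\rho(e^\zeta)\to0\ \text{ if }|\theta|\le\pi-\tfrac\delta2,\qquad|\phi_\rho(\zeta)|\le e^{-\rho t}\ \text{ if }\pi+\tfrac\delta2\le\theta\le3\pi.\tag{2.2}$$

### 2.4. Systems of phases

Unless stated otherwise, vector spaces are finite-dimensional over $\mathbb Q$. They are countable and have countably many subspaces. A basis is *adapted* to a chain of subspaces if every member of the chain is spanned by part of the basis. Any two chains have a common adapted basis.

A *seminorm* on $V$ is a function $v:V\to[0,\infty)$ such that
$$v(0)=0,\qquad v(qg)=v(g)\ \ (q\in\mathbb Q\setminus\{0\}),\qquad v(g+g')\le\max\{v(g),v(g')\}.$$
It is a *norm* if it vanishes only at $0$. Its sublevel sets form a finite chain. Its values $s_1\le\dots\le s_N$ on an adapted basis form its *spectrum*, and the number of non-zero $s_m$ is its *rank*. We have $s_m=\min_{\dim W=m}\max_Wv$. Hence the $m$-th smallest value of $v$ on any basis is at least $s_m$.

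For $W\subset W'$, the space $W'/W$ carries the seminorm $\min_{x\in W}v(g+x)$. A basis adapted to both $v$ and $W$ shows that the spectrum of $W'$ is the union, with multiplicity, of the spectra of $W$ and $W'/W$.

A *system of phases* is a family of functions $(v_g)_{g\in V}$ such that $g\mapsto v_g(\zeta)$ is a seminorm at each point $\zeta$. We write $\operatorname{rk}(\zeta)$ for its rank. For example, functions $u_1,\dots,u_N\ge0$ with disjoint supports give the system $v_g=\max\{u_m:g_m\ne0\}$ on $\mathbb Q^N$.

Suppose that the $v_g$ are uniformly Lipschitz. The functions of any quotient system are then Lipschitz too, and each agrees at every point with some $v_g$. At almost every point all these countably many functions are differentiable, and those with the same value have the same gradient. So every value in a spectrum has an *attached gradient*.

For $U=W'/W$, we write $\operatorname{tr}_U\beta(v,\nabla v)$ for the sum of $\beta$ over the spectrum of $U$ with the attached gradients. Almost everywhere,
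$$\operatorname{tr}_{W'}=\operatorname{tr}_W+\operatorname{tr}_{W'/W}.\tag{2.3}$$

## 3. Proof of Theorem 1.2

For (i) it suffices to consider finitely many functions $a_1,\dots,a_n$. Let $\gamma_j$ be their paths, and put $X=\bigcup\gamma_j$ and $f_j=f-a_j$. Fix $\sigma\in(\rho_n,1/2)$.

### 3.1. Tracts and void zones

Let $h$ be given by (B1), and choose $C_0$ such that $\log|f|\le C_0h$ on $X$. We call a component $D$ of $\mathbb C\setminus X$ a *tract* if $\log|f|>C_0h$ somewhere in $D$.

For a tract, $(\log|f|-C_0h)^+1_D$ is subharmonic in $\mathbb C$, so $D$ is unbounded and satisfies (2.1). Hence the number $q$ of tracts is finite. Outside the tracts $\log|f|\le C(1+|z|^\sigma)$, so $q\ge1$.

Fix a tract $D_1$, and choose branches $\log_j$ of the logarithm in $\mathbb C\setminus\gamma_j$ that agree on $D_1$. The image $S_j$ of $\log_j$ is the strip between a lift $\Gamma_j$ of $\gamma_j$ and $\Gamma_j+2\pi i$, and $|S_j|_t=2\pi$. Put
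$$Z_{jl}=\{z\notin\gamma_j\cup\gamma_l:\ \log_jz\ne\log_lz\}.$$
We write $j\sim l$ if $\log_j=\log_l$ on every tract. For an equivalence class $J$, the *void zone* $Z_J=\bigcup_{j,l\in J}Z_{jl}$ meets no tract.

**Lemma 3.1.** *There are at most $q$ classes. Outside a large disc and outside $X$, the zones of different classes are disjoint.*

*Proof.* Each lift $\Gamma$ of a path divides the $\zeta$-plane into a part above and a part below. We first prove the following.

$(\ast)$ *If a lift of a tract lies above $\Gamma$ and below $\Gamma'$, then for $t$ large every point above $\Gamma'$ is above $\Gamma$.*

Since $X$ meets each circle in a finite set, the lifted tract contains a simple curve $\Lambda$ going from a line $t=t_1$ to $t=+\infty$ within $\{t>t_1\}$. It divides this half-plane into an upper part $U^+$ and a lower part $U^-$.

For $t_0$ large, $\Gamma\cap\{t>t_0\}$ lies in just one of these parts. It cannot lie in $U^+$, since a vertical half-line going down from $\Lambda$ within $U^-$ would then show that $\Lambda$ is below $\Gamma$. So it lies in $U^-$, and likewise $\Gamma'\cap\{t>t_0\}\subset U^+$.

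From a point of $U^-$ with $t>t_0$, move vertically down, stopping if $\Lambda$ is reached. This does not cross $\Gamma'$, so the point is below $\Gamma'$. In the same way, the points of $U^+$ with $t>t_0$ are above $\Gamma$. This proves $(\ast)$.

Let $B(\Gamma)$ be the set of lifted tracts below $\Gamma$. By $(\ast)$ these sets are totally ordered by inclusion. Moreover, $j\sim l$ if and only if $B(\Gamma_j)=B(\Gamma_l)$. Let $B(\Gamma_l)$ be the smallest of the sets $B(\Gamma_j)$. The lift $\log_1D_1$ lies in every $S_j$, so
$$B(\Gamma_l)\subset B(\Gamma_j)\subsetneq B(\Gamma_l+2\pi i)\quad\text{for all }j.$$
The two extreme sets differ by $q$ elements, so there are at most $q$ classes.

Let $z\in(Z_J\cap Z_{J'})\setminus X$ be large, with $J\neq J'$. Some lift $\zeta$ of $z$ is above $\Gamma_j$ and below $\Gamma_l$, with $j,l\in J$. It is also above $\Gamma_{j'}+2\pi ik$ and below $\Gamma_{l'}+2\pi ik$, with $j',l'\in J'$ and $k\in\mathbb Z$. By symmetry we may assume that either $k\ge1$, or $k=0$ and $B(\Gamma_l)\subsetneq B(\Gamma_{j'})$.

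In the first case $\zeta$ is above $\Gamma_{j'}+2\pi i$ and below $\Gamma_l$, which contradicts $(\ast)$ applied to $\log_1D_1$. In the second case $(\ast)$ is contradicted for the pair $\Gamma_l,\Gamma_{j'}$. ∎

Consequently, for $t$ large,
$$\sum_{\text{tracts}}|D|_t+\sum_{\text{classes}}|Z_J|_t\le2\pi.\tag{3.1}$$

### 3.2. The phases on the logarithmic surface

Put $G_j(\zeta)=f_j(e^\zeta)1_{S_j}(\zeta)$.

**Lemma 3.2.** *There are $\kappa>0$ and functions $H_j$, holomorphic for $t>-2$, such that $|H_j-G_j|\le Ce^{\kappa t}$ for $t\ge0$.*

*Proof.* Fix $\mu'>\mu$, and let $d(\zeta)$ be the distance to $\partial S_j$. The function $f_j(e^\zeta)$ is bounded on $\partial S_j$. By Beurling's estimate,
$$\log|f_j(e^\zeta)|\le C+Ce^{\mu't}d^{1/2}\qquad(d\le1,\ t>-2).$$
So $G_j$ is bounded where $\chi=\min\{1,e^{2\mu't}d\}$ is less than $1$. The function $\chi G_j$ is locally Lipschitz, and $\psi=\bar\partial(\chi G_j)$ satisfies $|\psi|\le Ce^{2\mu't}1_{S_j}$.

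Solve $\bar\partial u=\psi$ in $\{t>-2\}$ with the weight $\varphi=2\kappa t+e^{-t}$, where $\kappa=2\mu'+1$. This is possible because $|S_j|_t=2\pi$. The interior estimate
$$|u(\zeta)|\le C\big(\|u\|_{L^2(B_1(\zeta))}+\|\psi\|_{L^\infty(B_1(\zeta))}\big)$$
gives $|u|\le Ce^{\kappa t}$ for $t\ge0$. Take $H_j=\chi G_j-u$. ∎

For a subset $J$ of a class, let $V_J$ be the space of vectors $g\in\mathbb Q^J$ with $\sum g_j=0$. Put
$$H_g=e^{-\kappa\zeta}\sum_{j\in J}g_jH_j,\qquad K_J(\zeta)=\{g\in V_J:\ g_j=0\text{ whenever }\zeta\in S_j\}.$$
By Lemma 3.2, $H_g$ is bounded on $\{\zeta: g\in K_J(\zeta)\}$. Counting dimensions gives
$$\operatorname{codim}K_J=\sum_{j\in J}1_{S_j}-1_{\bigcap_JS_j}.\tag{3.2}$$

**Growth of the phases.** Let $l\sim j$ with $l<j$, and let $\sigma_j\in(\rho_j,\sigma]$. In $Z_{jl}$ we have $\log|f|\le C(1+|z|^\sigma)$, and on its boundary $\log|f|\le C(1+|z|^{\sigma_j})$. By (B1) and (B2), the second bound holds throughout $Z_{jl}$, with a larger constant.

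The function $G_j-G_l$ equals $(a_l-a_j)(e^\zeta)$ on $S_j\cap S_l$ and vanishes outside $S_j\cup S_l$. The remaining points project into $Z_{jl}\cup\gamma_j\cup\gamma_l$. Hence
$$\log|H_j-H_l|\le Ce^{\sigma_jt}\qquad(t\ge0).\tag{3.3}$$

**Non-degeneracy of the phases.** We now verify hypothesis (a) of Theorem 1.5.

**Lemma 3.3.** *If $J$ is a class and $0\ne g\in V_J$, then $H_g$ is unbounded.*

*Proof.* Otherwise choose $g\ne0$ with $H_g$ bounded and with minimal support $I\subset J$.

Suppose that $I=\{j,l\}$. Since $S_j\cap S_l$ contains a lift of $D_1$, the function $p=a_l-a_j$ is polynomially bounded on $D_1$. By Wiman's theorem it is a polynomial, and $p\not\equiv0$. Therefore $\gamma_j$ and $\gamma_l$ are disjoint near infinity, and $f_j/p$ tends to $0$ on $\gamma_j$ and to $1$ on $\gamma_l$.

The function $\log_j-\log_l$ jumps across $\gamma_j$, so one of the two unbounded regions between these paths lies in $Z_{jl}$. By (B2), $f_j/p$ is bounded near infinity in that region. This contradicts Lindelöf's theorem.

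Suppose now that $I$ has $m\ge3$ elements. By minimality, the vectors of $V_I$ with bounded image form the line $\mathbb Qg$. Let $V$ be a complement of this line in $V_I$, and put $K=V\cap(K_I+\mathbb Qg)$. The vector $g$ belongs to $K_I(\zeta)$ only when $\zeta\notin\bigcup_IS_j$. So (3.2) gives
$$w(t)=2\pi m-\Big|\bigcap_IS_j\Big|_t-\Big|\bigcup_IS_j\Big|_t.$$
A point off the paths either has a lift in all these strips, or has at least two lifts in their union. Thus $w\le2\pi(m-2)$. On the other hand, (3.3) and Theorem 1.5 give $2\pi(m-2)\ge\pi(m-2)/\sigma$. This is impossible, since $\sigma<1/2$. ∎

### 3.3. Conclusion of the proof of (i)

Let $J$ be a class with $m\ge2$ elements and smallest element $l$. By (3.2), the family $K_J$ has $w(t)=2\pi(m-1)+|Z_J|_t$. We apply Theorem 1.5 to $V_J$, using Lemma 3.3 and (3.3), and let $\sigma_j\downarrow\rho_j$. This gives
$$\liminf_{T\to\infty}\frac1T\int_0^T|Z_J|_t\,dt\ \ge\sum_{j\in J\setminus\{l\}}\Big(\frac\pi{\rho_j}-2\pi\Big).$$
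Let $I$ be the set of the smallest elements of the classes. It contains $1$ and has at most $q$ elements. Averaging (3.1) and using (2.1), we get
$$\frac{\#I}\mu+\sum_{j\notin I}\Big(\frac1{\rho_j}-2\Big)\le2,$$
which implies (1.1). ∎

### 3.4. Proof of (ii)

Put $\delta_j=\pi/\rho_j-2\pi$. Let $q\ge1$ be such that the indices $j\ge2$ with $\delta_j\ge\pi/\mu$ are $2,\dots,q$. For $j>q$ we have $\rho_j>1/4$, and (1.1) reads
$$q\pi/\mu+\sum_{j>q}\delta_j\le2\pi.$$

**The asymptotic functions.** Put $\theta_q=2\pi-\pi/(2\mu)$. For $m>q$ put
$$\theta_m=\theta_{m-1}-\delta_m,\qquad\beta_m=\theta_{m-1}-\pi-\delta_m/2.$$
Define
$$a_j=j\,e_{\rho_j}\quad(j\le q),\qquad a_j(z)=a_q(z)+\sum_{q<m\le j}2^{-m}e_{\rho_m}(e^{-i\beta_m}z)\quad(j>q).$$
The values $a_j(0)$ are distinct. Among the terms of $a_j$ that have order $\rho_j$, the first has a coefficient larger than the sum of the others. So the Taylor coefficients of their sum are comparable to those of $e_{\rho_j}$, and $a_j$ has order exactly $\rho_j$.

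**A piecewise holomorphic model.** The rays $\arg z=\alpha_l:=(l-1)\pi/\mu$, $l=1,\dots,q$, divide the plane into $q$ sectors. For $l<q$, put $F=a_l$ in the $l$-th sector and let $\theta_l$ be the direction of its bisector. In the last sector, $\alpha_q<\theta<2\pi$, put
$$F(e^\zeta)=a_q(e^\zeta)+\sum_{m>q}2^{-m}\phi_{\rho_m}(\zeta-i\beta_m).$$
Every direction $\theta_j$ is at angular distance at least $\pi/(2\mu)$ from all the $\alpha_l$.

For $q\le j<m$ we have $\pi+\delta_m/2\le\theta_j-\beta_m\le3\pi$. For $q<m\le j$ we have $|\theta_j-\beta_m|\le\pi-\delta_m/2$. By (2.2), $F-a_j\to0$ along $\arg z=\theta_j$, for every $j$.

Moreover, $|F|\le C\exp(|z|^s)$ for $|z|\ge1$, with some $s<\mu$. For a finite sequence we can take $s<1/2$. For an infinite one, (1.1) forces $\mu>1/2$ and we take $s=1/2$.

**Removing the jumps.** Let $\ell_l=\{re^{i\alpha_l}:r\ge1\}$, let $\Delta_l$ be the jump of $F$ across $\ell_l$, and put $P_l(z)=P(e^{-i\alpha_l}z)$. Since $\Delta_l/P_l$ is integrable on $\ell_l$, the function
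$$\tilde f(z)=F(z)-\sum_{l=1}^q\frac{P_l(z)}{2\pi i}\int_{\ell_l}\frac{\Delta_l(\xi)}{P_l(\xi)(\xi-z)}\,d\xi$$
is well defined. By the Plemelj formula it is holomorphic for $|z|>1$.

The $l$-th integral is $O(1/\operatorname{dist}(z,\ell_l))$. Hence $\tilde f-F\to0$ along each ray $\arg z=\theta_j$. The mean value inequality for $\log^+|\tilde f|$ on unit discs gives $\log|\tilde f|\le C|z|^\mu$ for large $z$.

Let $f$ be the entire part of the Laurent series of $\tilde f$. It has order at most $\mu$, and $f-a_j\to0$ along $\arg z=\theta_j$. If its order is less than $\mu$, we add $(P(z)-1)/z$, which tends to $0$ along all these rays. ∎

## 4. A monotonicity formula for overlapping phases

A system of phases on a half-plane $\{t<b\}$ is called *regular* if the $v_g$ are subharmonic, vanish outside a common bounded set, and are Lipschitz and semiconvex with common constants. For such a system and for $U=W'/W$ we put
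$$E(U,t)=\int\operatorname{tr}_U|\nabla v|^2\,d\theta,\qquad A(U,t)=\int\operatorname{tr}_U|v\,\partial_tv|\,d\theta,\qquad w(U,t)=\int\operatorname{rk}_U\,d\theta.$$

### 4.1. Subharmonicity of the traces

**Lemma 4.1.** *For a regular system and a subspace $W$, the function $Q=\operatorname{tr}_Wv^2$ satisfies $\Delta Q\ge2\operatorname{tr}_W|\nabla v|^2$ in the sense of distributions.*

*Proof.* We have $Q=\min_B\sum_{g\in B}v_g^2$, the minimum being over the bases of $W$. So $Q$ is Lipschitz. The functions $v_g^2$ are uniformly semiconvex. Given $\zeta$ and $\eta$, choose a basis $B$ adapted to the seminorms at both $\zeta+\eta$ and $\zeta-\eta$. Then
$$Q(\zeta+\eta)+Q(\zeta-\eta)=\sum_B\big(v_g^2(\zeta+\eta)+v_g^2(\zeta-\eta)\big)\ge2\sum_Bv_g^2(\zeta)-C|\eta|^2\ge2Q(\zeta)-C|\eta|^2.$$
Thus $Q$ is semiconvex, and it suffices to check the inequality almost everywhere.

The countably many sets $\{Q=\sum_Bv_g^2\}$ cover the half-plane. At almost every point of such a set, the two functions have the same second-order expansion. Finally, $\Delta v_g^2\ge2|\nabla v_g|^2$ almost everywhere. ∎

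It follows that $I(W,t)=\int\operatorname{tr}_Wv^2\,d\theta$ is convex in $t$. It vanishes for $t$ very negative. Let $F(W,t)\ge0$ be half of its left derivative. Then, for all $t'<t$,
$$F(W,t)-F(W,t')\ge\int_{t'}^tE(W,s)\,ds,\tag{4.1}$$
and $F(W,t)=\int\operatorname{tr}_W(v\,\partial_tv)\,d\theta$ for almost every $t$.

### 4.2. An inequality on vertical lines

**Lemma 4.2.** *For almost every $t$ the following holds. Let $U=W'/W$ have dimension $d$, and let $R,b_1,\dots,b_d>0$. Suppose that $A(Y,t)\ge R(b_1+\dots+b_{\dim Y})$ for every subspace $Y\subset U$. Then*
$$\frac{E(U,t)}R\ge4\sum_{m=1}^d\sqrt{b_m}-\frac2\pi w(U,t).$$

*Proof.* Fix a line on which the attached gradients are defined almost everywhere, and drop $t$ from the notation. Let $\lambda$ be the Lipschitz constant and let $\varepsilon>0$ be small. Put $v^\varepsilon=(v-\varepsilon)^+$, attaching the gradient of $v$ to its positive values and the zero gradient to the value $0$.

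This truncation does not increase $E$, and it changes $A(Y)$ by at most $C\varepsilon$, uniformly in $Y$. So $v^\varepsilon$ satisfies the hypothesis with $R$ replaced by $R'=(1-C'\varepsilon)R$.

**Cutting the phases into pieces.** Let $h=\varepsilon/(2\lambda)$ and $\theta_j=jh$, and put $K_j=\{g\in U:v_g(\theta_j)\le\varepsilon/2\}$. On $[\theta_{j-1},\theta_{j+1}]$ we have $v_g^\varepsilon=0$ if $g\in K_j$, and $v_g>0$ if $g\notin K_j$. In particular,
$$h\sum_j\operatorname{codim}K_j\le w(U).\tag{4.2}$$
Consider the finite-dimensional space
$$\hat U=\{x=(x_j)_{j\in\mathbb Z}:\ x_j\in U/K_j,\ \ x_j\equiv x_{j+1}\bmod K_j+K_{j+1}\}.$$
For $x\in\hat U$, define $\hat v_x=v^\varepsilon_g$ on $[\theta_j,\theta_{j+1}]$, where $g$ is any representative of $x_j$ or of $x_{j+1}$. This is a uniformly Lipschitz system on the line. On each of these intervals it is the pull-back of $v^\varepsilon$ under the surjection $\hat U\to U/(K_j+K_{j+1})$. So it inherits attached gradients, and $\hat U$ has the same non-zero spectrum as $U$.

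The natural map $U\to\hat U$ preserves the functions $v_g^\varepsilon$. It is injective, because by hypothesis $v_g^\varepsilon\not\equiv0$ for $g\neq0$. We regard $U$ as a subspace of $\hat U$.

Choose a basis $e_1,\dots,e_P$ of $\hat U$ adapted to the two chains
$$\{x:x_k=0\text{ for }k\le j\},\qquad\{x:x_k=0\text{ for }k\ge j\}\qquad(j\in\mathbb Z).$$
Let $I_p$ be the smallest interval of integers containing the support of $e_p$.

We claim that the $e_p$ with $j\in I_p$ have linearly independent $j$-th components. Indeed, if $x_j=0$, then $x$ is the sum of two elements of $\hat U$ supported in $\{k<j\}$ and $\{k>j\}$. Both are combinations of vectors $e_p$ with $j\notin I_p$, and the claim follows.

By (4.2), the numbers $\ell_p=h\,\#I_p$ therefore satisfy $\sum\ell_p\le w(U)$. Also, $\hat v_{e_p}$ vanishes outside an interval of length $\ell_p$.

**Shortest pieces first.** Order the basis so that $\ell_1\le\dots\le\ell_P$, and let $\hat U_p$ be the span of $e_1,\dots,e_p$. Let $y_p$ be the function of the one-dimensional quotient $\hat U_p/\hat U_{p-1}$. It is Lipschitz and $0\le y_p\le\hat v_{e_p}$. Its attached gradient has the form $(\dot y_p,y_p')$ almost everywhere, where $y_p'=dy_p/d\theta$.

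By (2.3) and Wirtinger's inequality,
$$E(U)\ge\sum_p\int(\dot y_p^2+y_p'^2)\,d\theta\ge\sum_p\frac{2\pi}{\ell_p}\alpha_p,\qquad\alpha_p:=\int|y_p\dot y_p|\,d\theta.$$
Let $d_p=\dim(U\cap\hat U_p)$. Applying (2.3) to $U\cap\hat U_p\subset\hat U_p$ gives
$$\alpha_1+\dots+\alpha_p\ge R'(b_1+\dots+b_{d_p}).$$
Let $p_m$ be the first index with $d_p=m$. The indices $p_m$ are distinct. Since $1/\ell_p$ is non-increasing, summation by parts gives
$$E(U)\ge2R'\sum_{m=1}^d\frac{\pi b_m}{\ell_{p_m}}\ge2R'\sum_{m=1}^d\Big(2\sqrt{b_m}-\frac{\ell_{p_m}}\pi\Big)\ge R'\Big(4\sum_{m=1}^d\sqrt{b_m}-\frac2\pi w(U)\Big).$$
Letting $\varepsilon\to0$ finishes the proof. ∎

### 4.3. The monotonicity formula

Fix weights $c_1,\dots,c_N>0$ and $0<\tau\le1$, and put $\Sigma=\sum\sqrt{c_m}$. For a complete flag $V_1\subset\dots\subset V_N=V$ and numbers $R_1\le\dots\le R_N$ in $e^{\tau\mathbb Z}$, define
$$\Psi(t)=\sum_{m=1}^Nc_m\log R_m+\sum_{m=1}^N\Big(\frac1{R_m}-\frac1{R_{m+1}}\Big)F(V_m,t),\qquad\frac1{R_{N+1}}:=0.$$
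Let $\Phi(t)$ be the infimum of $\Psi(t)$ over all such choices. Each $\Psi$ is non-decreasing, and so is $\Phi$. This functional plays the role of the logarithm of the Alt–Caffarelli–Friedman product.

**Proposition 4.3.** *For a regular system, if $t_1<t_2<b$ and $\Phi(t_1)>-\infty$, then*
$$\Phi(t_2)-\Phi(t_1)\ge\int_{t_1}^{t_2}\Big(4e^{-\tau/2}\Sigma-\frac2\pi w(V,t)\Big)dt.$$

*Proof.* Put $\delta=(\tau-1+e^{-\tau})\min c_m>0$. Consider a choice of $\Psi$ and a time $s$, outside the null sets above, with $\Psi(s)\le\Phi(s)+\delta$.

Let $k<m\le k'$ be a maximal block of indices on which $R_m$ has a constant value $R$. Put $U=V_{k'}/V_k$, where $V_0=0$, and let $Y=W/V_k\subset U$ have dimension $d\ge1$.

Changing the flag inside the block does not change $\Psi$, so we may assume that $V_{k+d}=W$. Now replace $R_m$ by $e^{-\tau}R$ for $k<m\le k+d$. The sequence remains non-decreasing, so the new value of $\Psi(s)$ is at least $\Phi(s)$. That is,
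$$-\tau\sum_{m=k+1}^{k+d}c_m+(e^\tau-1)\frac{F(W,s)-F(V_k,s)}R\ge-\delta.$$
By (2.3) and the choice of $\delta$,
$$A(Y,s)\ge F(W,s)-F(V_k,s)\ge Re^{-\tau}\sum_{m=k+1}^{k+d}c_m.$$
So Lemma 4.2 applies to $U$. Adding over the blocks, we obtain
$$\sum_m\Big(\frac1{R_m}-\frac1{R_{m+1}}\Big)E(V_m,s)\ge4e^{-\tau/2}\Sigma-\frac2\pi w(V,s).\tag{4.3}$$

Let $t\in(t_1,t_2)$ be a point of differentiability of $\Phi$ and a Lebesgue point of $w(V,\cdot)$. For small $h>0$ choose $\Psi$ with $\Psi(t)\le\Phi(t)+h^2$. For $s\in[t-h,t]$ we then have $\Psi(s)\le\Psi(t)\le\Phi(s)+\delta$. By (4.1) and (4.3),
$$\Phi(t)-\Phi(t-h)\ge\Psi(t)-\Psi(t-h)-h^2\ge\int_{t-h}^t\Big(4e^{-\tau/2}\Sigma-\frac2\pi w(V,s)\Big)ds-h^2.$$
This bounds $\Phi'$ from below almost everywhere. Since $\Phi$ is non-decreasing, the claim follows. ∎

We next restate this in terms of suprema and remove the regularity assumption. For a seminorm $M$ with spectrum $M_1\le\dots\le M_N$, put $\mathcal L(M)=\sum c_m\log M_m$.

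**Corollary 4.4.** *Let $L\ge5$. Let $v$ be a system of subharmonic functions on $\{t<L\}$, bounded by $1$ and vanishing outside a common bounded set. Suppose that the integral of $\operatorname{rk}$ over every vertical strip of width $2$ is at most $C_0$. Put $\underline M_g=\sup_{t\le0}v_g$ and $\overline M_g=\sup v_g$. If $\underline M$ is a norm, then*
$$\mathcal L(\overline M)-\mathcal L(\underline M)\ge2\Sigma L-\frac1\pi\iint_{0<t<L}\operatorname{rk}\ -\ C,$$
*where $C$ depends only on the weights and on $C_0$.*

*Proof.* Assume first that $v$ is a regular system on $\{t<L-1\}$.

**Upper bound.** Take a flag adapted to $\overline M$, and let $R_m$ be the smallest element of $e^{\tau\mathbb Z}$ with $R_m\ge\overline M_m^2$. By convexity and monotonicity of $I$,
$$2F(V_m,L-3)\le\int_{L-2}^{L-1}I(V_m,t)\,dt\le C_0\overline M_m^2.$$
Hence $\Phi(L-3)\le2\mathcal L(\overline M)+C$.

**Lower bound.** In any flag, $V_m$ contains a vector $g$ with $\underline M_g\ge\underline M_m$. Choose a point with $t\le0$ at which $v_g\ge\underline M_m/2$. Consider the rectangle centred there, of width $2$ and height $\max\{2,C_0\}$. The function $v_g$ vanishes on at least half of it. By (4.1), Poincaré's inequality and the mean value inequality,
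$$F(V_m,1)\ge\iint_{t<1}|\nabla v_g|^2\ge c\,\underline M_m^2.$$
The second sum in $\Psi(1)$ is therefore at least $c\,\underline M_k^2/R_k$ for each $k$, and so at least $\frac cN\sum_k\underline M_k^2/R_k$. Minimizing in each $R_k$ gives $\Phi(1)\ge2\mathcal L(\underline M)-C$.

These constants do not depend on $\tau$. Proposition 4.3 with $\tau\to0$ proves the claim for regular systems.

**Regularization.** In general, let $\delta$ be half the smallest positive value of $\underline M$. For $0<\varepsilon<1$ and $t<L-1$ put
$$v_g^\varepsilon(\zeta)=\Big(\sup_\eta\big\{v_g(\eta)-|\zeta-\eta|^2/\varepsilon\big\}-\delta\Big)^+.$$
Only points with $|\eta-\zeta|\le\sqrt\varepsilon$ matter in the supremum, and $v^\varepsilon$ is a regular system. It satisfies $\sup v_g^\varepsilon\le\overline M_g$ and $\sup_{t\le0}v_g^\varepsilon\ge\underline M_g/2$.

If $v_g(\zeta)=0$, upper semicontinuity gives $v_g^\varepsilon(\zeta)=0$ for small $\varepsilon$. Applying this to a basis of the kernel at $\zeta$, we get $\operatorname{rk}^\varepsilon(\zeta)\le\operatorname{rk}(\zeta)$ for small $\varepsilon$. By dominated convergence, $\iint(\operatorname{rk}^\varepsilon-\operatorname{rk})^+\to0$. The regular case, with $C_0+1$ in place of $C_0$, now gives the result. ∎

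## 5. Proof of Theorem 1.5

We take the non-increasing weights $c_m=\sigma_m^{-2}$, so that $\Sigma=\sum1/\sigma_m$. Let $w_0=\sup w$, and put
$$M_g(t)=\max\Big\{1,\ \sup_{0\le\operatorname{Re}\zeta\le t}\log|H_g(\zeta)|\Big\}.$$
For $g\ne0$ we have $M_g(t)\to\infty$. By the three lines theorem, for large $t$ this number is the supremum of $\log|H_g|$ on the line $\operatorname{Re}\zeta=t$. The map $g\mapsto M_g(t)$ satisfies the axioms of a seminorm up to additive errors that do not depend on $t$.

Let $\mathcal B_1\subset\mathcal B_2\subset\dots$ be finite sets of ordered bases of $V$ which exhaust all ordered bases, with $(g_1,\dots,g_N)\in\mathcal B_1$. Define
$$\Theta_p(t)=\min_{(e_m)\in\mathcal B_p}\sum_mc_m\log M_{e_m}(t).$$
This function is non-decreasing, and $0\le\Theta_p(t)\le\Sigma t+C$ by (b). Fix $L\ge6$ and put
$$X_p(t)=\Theta_p(t+L)-\Theta_p(t),\qquad Y(t)=2\Sigma L-\frac1\pi\int_t^{t+L}w\ -\ C_1.$$

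**Lemma 5.1.** *There is a constant $C_1$, independent of $L$, with the following property. Suppose that $t_k\to\infty$, that $Y(t_k)\to y$, and that $X_p(t_k)\to x_p\in[0,\infty]$ for every $p$. Then $x_p\ge y$ for all large $p$.*

*Proof.* We pass to subsequences without changing notation.

**Separation of the scales.** We may assume that all the ratios $M_g(t_k+s)/M_{g'}(t_k+s')$, with $s,s'\in\{0,L\}$, converge in $[0,\infty]$. For $g\ne0$, the vectors $g'$ for which $M_{g'}(t_k+L)/M_g(t_k+L)$ is bounded form a subspace. These subspaces form a chain $0=W_0\subsetneq W_1\subsetneq\dots\subsetneq W_r=V$.

For each $l$ choose $g\in W_l\setminus W_{l-1}$ and put $\Lambda_k^l=M_g(t_k+L)$. The limits
$$\overline m_g=\lim_k\frac{M_g(t_k+L)}{\Lambda_k^l},\qquad\underline m_g=\lim_k\frac{M_g(t_k)}{\Lambda_k^l}\qquad(g\in W_l)$$
define a norm $\overline m$ and a seminorm $\underline m\le\overline m$ on $U_l=W_l/W_{l-1}$. We choose the normalizing vector so that $\max\overline m=1$.

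Define $\mathcal L_l$ and $\Sigma_l$ using the weights $c_m$ with $\dim W_{l-1}<m\le\dim W_l$. Let $\lambda_k$ be the sum of $c_m\log\Lambda^l_k$ over all $l$ and the corresponding $m$.

Consider $m=\dim W_{l-1}+d$ independent vectors, where $1\le d\le\dim U_l$. Either one of them lies outside $W_l$, or their images span a subspace of $U_l$ of dimension at least $d$. So for any fixed basis, the $m$-th smallest of the numbers $M_e(t_k+L)$ is at least $(\overline m_d-o(1))\Lambda^l_k$. Since the weights are non-increasing and $\mathcal B_p$ is finite,
$$\liminf_k\big(\Theta_p(t_k+L)-\lambda_k\big)\ge\sum_l\mathcal L_l(\overline m).$$

Next, lift to $V$ bases of the spaces $U_l$ adapted to $\underline m$, each in increasing order. The resulting ordered basis belongs to $\mathcal B_p$ for large $p$. For such $p$, with $\log0=-\infty$,
$$\limsup_k\big(\Theta_p(t_k)-\lambda_k\big)\le\sum_l\mathcal L_l(\underline m).$$
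Thus $x_p\ge\sum_l(\mathcal L_l(\overline m)-\mathcal L_l(\underline m))$ for large $p$. In particular, we may assume that each $\underline m$ is a norm.

Let $K_l(\zeta)$ be the image of $K(\zeta)\cap W_l$ in $U_l$, and let $w_l(t)=\int\operatorname{codim}K_l\,d\theta$. Then $\sum_lw_l=w$. It remains to prove that, along a subsequence,
$$\mathcal L_l(\overline m)-\mathcal L_l(\underline m)\ge2\Sigma_lL-\frac1\pi\liminf_k\int_{t_k}^{t_k+L}w_l\ -\ C,\tag{5.1}$$
with $C$ depending only on the weights and on $w_0$.

**Localization.** Fix $l$ and write $\Lambda_k=\Lambda^l_k$. Choose $\varepsilon>0$ such that $4\varepsilon(L+1)$ is less than every positive value of $\underline m$. For $g\in W_l$ and $t<L-1$ put
$$u_{g,k}(\zeta)=\Big(\frac{\log|H_g(t_k+\zeta)|}{\Lambda_k}-\varepsilon(L+1-t)\Big)^+.$$
For $k$ large, depending on $g$, this function is subharmonic, is at most $1$, and vanishes for $t\le L-1/\varepsilon$. We extend it by zero to the left.

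Fix a basis of $W_l$. Let $\mathcal E_k$ be the set of points with $L-1/\varepsilon\le t\le L-1$ at which $\log|H_e(t_k+\zeta)|\ge\varepsilon\Lambda_k$ for some $e$ in this basis. For each $g\in W_l$, the function $u_{g,k}$ vanishes outside $\mathcal E_k$ when $k$ is large.

On a unit disc centred in $\mathcal E_k$ we have $\log|H_e|\le2\Lambda_k$. By (c), we have $\log|H_e|\le\varepsilon\Lambda_k/2$ wherever $K=V$. The mean value inequality shows that $\{K(t_k+\cdot)\ne V\}$ occupies an area at least $\pi\varepsilon/4$ of this disc. Since $w\le w_0$, the set $\mathcal E_k$ is covered by at most $P$ closed discs of radius $2$, with $P$ independent of $k$.

Take the union of the open intervals of length $6$ centred at the ordinates of the centres of these discs. Translate its components so that they become disjoint subintervals of $[0,6P]$. Move the functions $u_{g,k}$ and the subspaces $K_l(t_k+\cdot)$ with the corresponding horizontal strips. Elsewhere, and also for $t\le L-1/\varepsilon$, put $u_{g,k}=0$ and $K_l=U_l$. The functions remain subharmonic, since they vanish near the edges of the strips.

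**The limit system.** By a diagonal argument, $u_{g,k}\to u_g$ in $L^1_{loc}$ and almost everywhere, for every $g\in W_l$. The limits are subharmonic, bounded by $1$, and vanish outside a common bounded set. They satisfy the seminorm axioms almost everywhere, hence everywhere, and $u_g=0$ for $g\in W_{l-1}$. So they form a system of phases on $U_l$.

We have $\sup u_g\le\overline m_g$. For $g\notin W_{l-1}$, Hartogs' lemma on the segment $\{t=0,\ 0\le\theta\le6P\}$ gives
$$\sup_{t\le0}u_g\ge\underline m_g-\varepsilon(L+1)\ge\underline m_g/2.$$

The subspaces $K$ take finitely many values, and $H_g$ is bounded where $g\in K$. Hence, almost everywhere, the rank of $u$ is at most the lower limit of the codimensions of the translated subspaces $K_l$. By Fatou's lemma, the integral of the rank is at most $2w_0$ over each vertical strip of width $2$. Over $\{0<t<L-1\}$ it is at most $\liminf_k\int_{t_k}^{t_k+L}w_l$.

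Corollary 4.4, with $L-1$ in place of $L$, now gives (5.1). ∎

**Conclusion of the proof.** Choose $T_j\to\infty$ along which $\frac1{T}\int_0^Tw$ tends to its lower limit $\overline w$. Let $\nu_j$ be the image of the normalized Lebesgue measure on $[0,T_j]$ under the map
$$t\mapsto\big(Y(t),X_1(t),X_2(t),\dots\big).$$
Since $Y$ is bounded, this map takes values in a compact metrizable space $[-c,c]\times[0,\infty]^{\mathbb N}$. Let $\nu$ be a weak limit of a subsequence of $(\nu_j)$.

Every point $(y,x_1,x_2,\dots)$ in the support of $\nu$ is a limit of values of the map along some sequence $t_k\to\infty$. By Lemma 5.1, $\liminf_px_p\ge y$ on the support. For each $p$,
$$\int x_p\,d\nu\le\limsup_j\frac1{T_j}\int_0^{T_j}X_p\,dt\le\limsup_j\frac1{T_j}\int_{T_j}^{T_j+L}\Theta_p\,dt\le\Sigma L.$$
By Fatou's lemma,
$$2\Sigma L-\frac{L\overline w}\pi-C_1=\int y\,d\nu\le\Sigma L.$$
Dividing by $L$ and letting $L\to\infty$, we obtain $\overline w\ge\pi\Sigma$. ∎

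## 6. Further remarks and open questions

### 6.1. Lower order

If $f$ has finite order at least $1/2$, then (1.1) also holds with $\mu$ equal to its lower order. Indeed, Carleman's inequality gives the bound in (2.1) for all tracts along one sequence of radii that realizes the lower order. The bound for the void zones holds along every sequence.

Finite order is used in Lemma 3.2. We have not treated functions of infinite order and finite lower order.

### 6.2. Borderline growth

Theorem 1.2 concerns orders only. It does not recover the statements on the type of $f$ in [F] and [H]. It also gives no bound for asymptotic functions of order $1/2$ and minimal type. We do not know whether an entire function of finite order can have uncountably many of these.
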